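\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\BR}{\underline{R}}
\newcommand{\AR}{\widetilde{R}}
\title{On explicit tensors of rank at least $n^{2/\sqrt{3}-o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
An old problem in algebraic complexity is to construct explicit $n\times n\times n$ tensors of large rank. We give tensors with entries $0$ and $1$ whose rank, border rank and asymptotic rank are at least $n^{2/\sqrt3-o(1)}$ over every field. More generally, if $a,b,c$ are the sides of an acute triangle, then for the format $n^a\times n^b\times n^c$ our exponent is the diameter of the circumscribed circle. We use the Euclidean pricing theorem of OpenAI to reduce the problem to a rank minimization problem, which we treat with symmetric functions.
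\end{abstract}
\maketitle

\section{Introduction}
Throughout, $\F$ is an arbitrary field and logarithms have base $2$. The rank $R(T)$ of a tensor $T$ is the least number of pure tensors with sum $T$. The border rank $\BR(T)$ is the least $r$ such that $T$ lies in the Zariski closure of the tensors of rank at most $r$ over $\overline\F$. This paper is about three problems.

\subsection*{Explicit Tensor Rank (ETR)}
Construct $n\times n\times n$ tensors, in time polynomial in $n$, whose rank is at least $n^{\gamma}$ for a constant $\gamma>1$ that is as large as possible.

\subsection*{Asymptotic Rank (AR)}
Let $T^{\boxtimes k}$ be the $k$-th Kronecker power of a tensor $T$ of order $3$. In a given format, find a tensor whose asymptotic rank $\AR(T)=\lim_k R(T^{\boxtimes k})^{1/k}$ is large.

\subsection*{Crossing Rank Minimization (CRM)}
For a tensor $S$ of order $4$, let $\rank_{ij}S$ be the rank of the matrix whose rows are indexed by the factors $i,j$ and whose columns are indexed by the other two factors. Write the crossing tensor
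$$
C(n_1,n_2)=\sum_{i=1}^{n_1}\sum_{j=1}^{n_2}e_i\otimes e_j\otimes e_i\otimes e_j
$$
as $S+S'$ so that $\rank_{12}S$ and $\rank_{14}S'$ are both small.
\medskip

Up to a factor $2$, the rank of a tensor is the number of nonscalar multiplications needed to compute the corresponding bilinear map (\cite[Chapter 14]{BCS}). A general $n\times n\times n$ tensor has rank of order $n^2$. The bounds for explicit tensors that we know from the literature are linear. They include $3n-O(\log n)$ for rank (\cite{AFT}), and $2.02n$ (\cite{LM}) and $3n-O(n^{3/4})$ (\cite{Lovitz}) for border rank. Linear flattenings cannot give more than a linear bound (\cite{EGOW,Buczynski}). Much larger ranks are known if one allows entries such as roots of unity of very large order (see \cite{Narayanan}).

The AR problem goes back to Strassen (\cite{Strassen}). The asymptotic rank conjecture, in its extended form, asserts that $\AR(T)\leq n$ for all $n\times n\times n$ tensors. Kaski and Micha\l ek constructed explicit tensors that are universal for this question (\cite{KM}).

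The CRM problem is a form of the sum-of-squares problem studied in \cite{HWY}. For $n_1=n_2=n$, the trivial solution has rank $n^2$. Hrube\v s obtained $O(n^{1.62})$ for the sum-of-squares problem (\cite{Hrubes}), and this was improved to $n^{\sqrt2+o(1)}$, by a construction involving integer partitions, in \cite[Theorem 35]{Ring}. In the other direction, Liu and Sra deduced superlinear lower bounds for sums of squares from the Euclidean pricing theorem of OpenAI (\cite{OpenAI}; see \cite[\S1.1]{Raz}).

We will show that, by the same pricing theorem, \emph{upper} bounds for CRM imply \emph{lower} bounds for tensor rank. In the next two theorems, $a,b,c$ are positive integers that are the side lengths of an acute triangle, and $D$ is the diameter of its circumscribed circle. Note that $D>\max\{a,b,c\}$.

\begin{theorem}\label{thm:ETR}
There are tensors $U_n$ of format $n^a\times n^b\times n^c$ with entries in $\{0,1\}$, each entry computable in time polynomial in $\log n$, such that over every field
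$$
R(U_n),\ \BR(U_n),\ \AR(U_n)\ \geq\ n^{D-o(1)}.
$$
The $o(1)$ term does not depend on the field. For $a=b=c=1$ the exponent is $2/\sqrt3=1.1547\ldots$
\end{theorem}

In the other two theorems, $\K$ is any field with a nonzero element that is not a root of unity.

\begin{theorem}\label{thm:AR}
For every $\varepsilon>0$ there is an $m_0$, independent of $\K$, such that for every $m\geq m_0$ some tensor $T$ over $\K$ of format $m^a\times m^b\times m^c$ has $\AR(T)\geq m^{D-\varepsilon}$.
\end{theorem}

\begin{theorem}\label{thm:CRM}
Let $a_1,a_2,c_1,c_2$ be positive real numbers with $c_1^2+c_2^2>2a_1^2+2a_2^2$. There is an $m_0$, independent of $\K$, such that for every $m\geq m_0$ we can write
$$
C(\lfloor m^{a_1}\rfloor,\lfloor m^{a_2}\rfloor)=S+S'
$$
over $\K$, with $\rank_{12}S\leq m^{c_1}$ and $\rank_{14}S'\leq m^{c_2}$.
\end{theorem}

Square matrix multiplication has rank $n^{\omega/2+o(1)}$ as an $n\times n\times n$ tensor. By the bound $\omega\leq 9/4$ announced by OpenAI, its exponent is at most $9/8$, which is smaller than $2/\sqrt3$. So Theorem~\ref{thm:ETR} goes beyond what any lower bound on $\omega$ could give for that tensor. It does not reach the exponent $2$ of general tensors, and Remark~\ref{rem:optimal} shows that $2/\sqrt3$ is the limit of our method.

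The pricing theorem is the one deep result that we use without proof. We know the preprints \cite{OpenAI} only through the account in \cite{Raz}. For this reason we claim no priority for the bare existence of explicit tensors of superlinear rank; our contribution is the exponent $D$.

The proof is a chain of reductions:
$$
\mbox{ETR}\ \overset{\S\ref{sec:ETR}}{\Longrightarrow}\ \mbox{AR}\ \overset{\S\ref{sec:AR}}{\Longrightarrow}\ \mbox{CRM}\ \overset{\S\ref{sec:CRM}}{\Longrightarrow}\ \mbox{counting partitions}.
$$

\section{Reduction from {\bf ETR} to {\bf AR}}\label{sec:ETR}
In this section we deduce Theorem~\ref{thm:ETR} from Theorem~\ref{thm:AR}, using the universal tensors of \cite{KM}. We say that $T'$ is a \emph{restriction} of $T$ if it is obtained from $T$ by applying a linear map to each factor. Restriction does not increase rank or asymptotic rank.

Write $[N]=\{1,\dots,N\}$. For $m\geq2$ and $k\geq0$, define
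$$
I=[m^a]\times[m^b]\times[m^c],\qquad M=|I|=m^{a+b+c},\qquad G=\{0,1,\dots,k\}^I.
$$
The \emph{type} of three words $x\in[m^a]^k$, $y\in[m^b]^k$, $z\in[m^c]^k$ is the element $g\in G$ for which $g(\tau)$ is the number of positions $i$ with $(x_i,y_i,z_i)=\tau$. Let
$$
U_{m,k}=\sum_{x,y,z}e_{g,x}\otimes e_{g,y}\otimes e_{g,z},\qquad\mbox{where $g$ is the type of $(x,y,z)$}.
$$
The three factors of $U_{m,k}$ have dimensions $(k+1)^Mm^{ak}$, $(k+1)^Mm^{bk}$ and $(k+1)^Mm^{ck}$.

\begin{lemma}\label{lem:universal}
Over any field, and for any tensor $T$ of format $m^a\times m^b\times m^c$, we have $\AR(U_{m,k})\geq\AR(T)^k$.
\end{lemma}
\begin{proof}
Let $T_\tau$, $\tau\in I$, be the entries of $T$, and put $T^g=\prod_\tau T_\tau^{g(\tau)}$, where $0^0=1$. If $(x,y,z)$ has type $g$, then the entry of $T^{\boxtimes k}$ at $(x,y,z)$ is $T^g$. So the maps $e_{g,x}\mapsto T^ge_x$, $e_{g,y}\mapsto e_y$ and $e_{g,z}\mapsto e_z$ restrict $U_{m,k}$ to $T^{\boxtimes k}$.
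\end{proof}

For $n\geq16$, let $m=\lfloor\log\log n\rfloor$ and let $k$ be the largest integer with $(k+1)^Mm^k\leq n$. We define $U_n$ by padding $U_{m,k}$ with zeros to the format $n^a\times n^b\times n^c$.

\begin{proof}[Proof of Theorem~\ref{thm:ETR}, assuming Theorem~\ref{thm:AR}]
To compute an entry of $U_n$, we decode the three indices and count letters in three words of length $k\leq\log n$. This takes time polynomial in $\log n$. By the maximality of $k$,
$$
k\log m\geq\log n-M\log(k+2)-\log m=(1-o(1))\log n.
$$
Let $\K=\overline\F(q)$ be the field of rational functions in one variable. Since $m\to\infty$, Theorem~\ref{thm:AR} and Lemma~\ref{lem:universal} show that over $\K$ we have
$$
\AR(U_n)\geq m^{k(D-o(1))}=n^{D-o(1)}.
$$
Extending the field does not increase rank, so the same bound on $\AR(U_n)$ holds over $\overline\F$ and over $\F$. Finally, $\AR\leq\BR$ over $\overline\F$ (\cite[Chapters 15 and 20]{BCS}), and $\BR\leq R$.
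\end{proof}

\begin{example}
The triangle with sides $h,h,1$ is acute for every integer $h\geq1$, and
$$
D=\frac{2h^2}{\sqrt{4h^2-1}}>h+\frac1{8h}.
$$
We can view $U_n$ as a tensor in $(\F^n)^{\otimes(2h+1)}$, and this does not decrease its rank or border rank. So in every odd order $2h+1$ we get explicit tensors of border rank at least $n^{h+1/(8h)}$ for large $n$. The rank bound of \cite{AFT} for this format is of order $n^h$.
\end{example}

\section{Reduction from {\bf AR} to {\bf CRM}}\label{sec:AR}
A \emph{placed tensor} is a tensor over $\K$, of any order, together with a point of the Euclidean plane for each of its factors. Several factors may be at the same point. For a finite nonempty set $V$ in the plane, let $\delta(V)$ be half the perimeter of its convex hull, so that $\delta(\{v,v'\})=|v-v'|$. The following is the planar case of the Euclidean pricing theorem (\cite{OpenAI}), in the form given in \cite[Definition 4.6, Theorems 1 and 2]{Raz}.

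\begin{theorem}[OpenAI]\label{thm:price}
Over every field there is a function $H$ from placed tensors to $\{-\infty\}\cup[0,\infty)$, called the price, with the following properties.
\begin{enumerate}
\item A zero tensor has price $-\infty$. A nonzero tensor with all factors at one point has price $0$. Inserting or deleting a factor of dimension $1$ does not change the price.
\item $H(T\otimes T')=H(T)+H(T')$, where every factor keeps its point.
\item Applying a linear map to the tensor product of the factors at one point does not increase the price.
\item If the factors of $\sum_{i=1}^re_i\otimes\cdots\otimes e_i$ are at distinct points that form the set $V$, then its price is $\delta(V)\log r$.
\item If $T$ and $T'$ have the same format and the same placement, with set of points $V$, then $H(T+T')\leq\max\{H(T),H(T')\}+\delta(V)$.
\end{enumerate}
\end{theorem}

We need three consequences. The first two are the routing argument used in \cite[\S5.3]{Raz}.

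\begin{lemma}\label{lem:price}\
\begin{enumerate}
\item[(a)] If $S$ is obtained from $T\otimes T'$ by contracting a factor of $T$ with a factor of $T'$ at the same point, then $H(S)\leq H(T)+H(T')$.
\item[(b)] If the factors of $T$ have dimensions $n_i$ and are at the points $v_i$, then for every point $v$ we have $H(T)\leq\sum_i|v_i-v|\log n_i$.
\item[(c)] If $T\neq0$ has order $3$ and is placed at distinct points $v_1,v_2,v_3$, then
$$
H(T)\leq\delta(\{v_1,v_2,v_3\})\log\AR(T).
$$
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from (1), (2) and (3). For (b), start with all factors of $T$ at $v$, so that the price is at most $0$. If $v_i\neq v$, we move the $i$-th factor by contracting it with an identity matrix placed at $v$ and $v_i$. By (a) and (4), this raises the price by at most $|v_i-v|\log n_i$. For (c), note that $T^{\boxtimes k}$ has price $kH(T)$, and is a restriction of $\sum_{i=1}^re_i\otimes e_i\otimes e_i$ with $r=R(T^{\boxtimes k})$. Apply (3) and (4) and let $k\to\infty$.
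\end{proof}

Next we choose the points. Going around the triangle with sides $a,b,c$ gives unit vectors $u_1,u_2,u_3$ with
\begin{equation}\label{eq:balance}
au_1+bu_2+cu_3=0.
\end{equation}
Let $\theta_1,\theta_2,\theta_3<\pi/2$ be the angles opposite to $a,b,c$. For $i\neq j$, the angle between $u_i$ and $u_j$ is $\theta_i+\theta_j$. Define
$$
v_i=\frac{u_i}{\cos\theta_i},\qquad\delta_0=\delta(\{v_1,v_2,v_3\}).
$$
In suitable orthonormal coordinates we have $v_i=(1,\tan\theta_i)$ and $v_j=(1,-\tan\theta_j)$. So $|v_i-v_j|=\tan\theta_i+\tan\theta_j$, and $\delta_0=\sum_i\tan\theta_i$. The law of sines says that $(a,b,c)=D(\sin\theta_1,\sin\theta_2,\sin\theta_3)$. It follows that
\begin{equation}\label{eq:D}
a|v_1|+b|v_2|+c|v_3|=D\delta_0.
\end{equation}

We will split a crossing tensor as $S+S'$ in such a way that $S'$ is cheaper than the crossing tensor. Then $S$ has to be expensive, and so does one of the two tensors of order $3$ in a rank factorization of $S$.

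\begin{proof}[Proof of Theorem~\ref{thm:AR}, assuming Theorem~\ref{thm:CRM}]
Fix real numbers $0<\sigma<1$ and $L>0$. All $O(1)$ terms below are bounded independently of $m$ and $\K$. Let $d=|au_1-bu_2|>0$. By (\ref{eq:balance}) and the parallelogram law, $c^2+d^2=2a^2+2b^2$. Because $\sigma<1$, we can choose $d'$ with
$$
0<d'<\sigma d\qquad\mbox{and}\qquad c^2+d'^2>2(\sigma a)^2+2(\sigma b)^2.
$$
Put $n_1=\lfloor m^{\sigma a}\rfloor$ and $n_2=\lfloor m^{\sigma b}\rfloor$. For large $m$, Theorem~\ref{thm:CRM} gives
$$
C:=C(n_1,n_2)=S+S',\qquad\rank_{12}S\leq m^c,\qquad\rank_{14}S'\leq m^{d'}.
$$
We place the factors $1,2,3,4$ of these tensors at $v_1,\ v_2,\ -Lu_1,\ -Lu_2$. The tensor $C$ is the product of two identity matrices, one on the factors $1,3$ and one on the factors $2,4$. Properties (2) and (4) give
\begin{equation}\label{eq:C}
H(C)=h\log m+O(1),\qquad\mbox{where}\quad h=\sigma\big(a|v_1|+b|v_2|+(a+b)L\big).
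\end{equation}

We first bound $H(S')$. A rank factorization writes $S'$ as the contraction of two tensors of order $3$ along a new factor of dimension at most $m^{d'}$. One of them carries the factors $1,4$ and the other carries $2,3$. Place the new factor at the origin, and let $f=(au_1-bu_2)/d$. For $\eta\geq0$, apply Lemma~\ref{lem:price}(b) to the first tensor with $v=\eta f$, and to the second with $v=0$. Together with Lemma~\ref{lem:price}(a), this gives $H(S')\leq\varphi(\eta)\log m$, where
$$
\varphi(\eta)=\sigma a|v_1-\eta f|+\sigma b|Lu_2+\eta f|+d'\eta+\sigma b|v_2|+\sigma aL.
$$
We have $\varphi(0)=h$ and
$$
\varphi'(0)=d'-\sigma\langle au_1-bu_2,f\rangle=d'-\sigma d<0.
$$
So there is a constant $h'<h$ with $H(S')\leq h'\log m$. By (\ref{eq:C}) and property (5), for large $m$ we must have
\begin{equation}\label{eq:S}
H(S)\geq h\log m-O(1).
\end{equation}

In the same way, $S$ is the contraction of tensors $T$ and $T'$ of order $3$ along a new factor of dimension at most $m^c$, where $T$ carries the factors $1,2$ and $T'$ carries $3,4$. This time we place the new factor at $v_3$. For $i=1,2$ we have
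$$
|Lu_i+v_3|\leq L+\langle u_i,v_3\rangle+\frac{|v_3|^2}{2L},
$$
and $\langle au_1+bu_2,v_3\rangle=-c|v_3|$ by (\ref{eq:balance}). So Lemma~\ref{lem:price}(b) with $v=v_3$ gives
$$
H(T')\leq\sigma\Big((a+b)L-c|v_3|+\frac{(a+b)|v_3|^2}{2L}\Big)\log m.
$$
The tensor $T$ is nonzero and is placed at $v_1,v_2,v_3$. From Lemma~\ref{lem:price}(a),(c), together with (\ref{eq:S}) and (\ref{eq:D}), we get
$$
\delta_0\log\AR(T)\geq H(T)\geq H(S)-H(T')\geq\sigma\Big(D\delta_0-\frac{(a+b)|v_3|^2}{2L}\Big)\log m-O(1).
$$
If $\sigma$ is close enough to $1$ and $L$ is large enough, then $\AR(T)\geq m^{D-\varepsilon}$ for all large $m$. After padding with zeros, $T$ has format $m^a\times m^b\times m^c$.
\end{proof}

\begin{example}
Let $a=b=c=1$. The vectors $u_i$ make angles of $2\pi/3$, and $d=\sqrt3$. So we use a splitting of $C(n,n)$ with ranks close to $n$ and $n^{\sqrt3}$. We have $v_i=2u_i$ and $\delta_0=3\sqrt3$. The price of $T$ is close to $6\log n$, which gives the exponent $6/(3\sqrt3)=2/\sqrt3$.
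\end{example}

\begin{remark}\label{rem:optimal}
For the format $n\times n\times n$, no choice of tensor or of points gives a larger exponent in Lemma~\ref{lem:price}(c). Indeed, take any $v_1,v_2,v_3$, and let $v$ minimize $\sum_i|v_i-v|$. There are vectors $f_i$ of length at most $1$ with $\sum_if_i=0$ and $\langle f_i,v_i-v\rangle=|v_i-v|$. By Jung's theorem we can write $f_i=w_{i+1}-w_{i-1}$ with $|w_i|\leq1/\sqrt3$, where indices are taken modulo $3$. Then
$$
\sum_i|v_i-v|=\sum_i\langle w_i,v_{i-1}-v_{i+1}\rangle\leq\frac2{\sqrt3}\,\delta(\{v_1,v_2,v_3\}),
$$
and the claim follows from Lemma~\ref{lem:price}(b).
\end{remark}

\section{Reduction from {\bf CRM} to counting partitions}\label{sec:CRM}
Let $p(r)$ be the number of partitions of $r$. We will construct a polynomial $P(z)$ with tensor coefficients such that $P(1)$ is a crossing tensor, the lowest coefficients have small $\rank_{12}$, and the highest coefficients have small $\rank_{14}$. The ingredients are known from the theory of vertex operators (\cite{CO,AFS}); in particular, the polynomial $N_{\lambda\mu}$ below is a Nekrasov factor (\cite{Nekrasov}). We prove the properties that we need. For now $q$ is an indeterminate, and a bar denotes the substitution $q\mapsto q^{-1}$.

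For a partition $\lambda=(\lambda_1,\lambda_2,\dots)$, define
$$
M_\lambda=\{\lambda_i-i\mid i\geq1\},\qquad\alpha_\lambda=\sum_{i\geq1}(q^{\lambda_i-i}-q^{-i}),\qquad\beta_\lambda=\frac{\alpha_\lambda}{1-q^{-1}}.
$$
We have $\alpha_\lambda(1)=0$ and $\alpha_\lambda'(1)=|\lambda|$. So $\beta_\lambda$ lies in $\Z[q,q^{-1}]$ and $\beta_\lambda(1)=|\lambda|$. Put $\gamma_\lambda=\beta_\lambda'(1)\in\Z$. For two partitions $\lambda,\mu$ of $r$, define
$$
E_{\lambda\mu}=\bar\beta_\lambda+\beta_\mu-\bar\alpha_\lambda\alpha_\mu=\sum_{k\in\Z}\ell_kq^k.
$$

\begin{lemma}\label{lem:E}
The integers $\ell_k$ are nonnegative, and $\ell_0=0$ if and only if $\lambda=\mu$. Moreover, $\sum_k\ell_k=2r$ and $\sum_kk\ell_k=\gamma_\mu-\gamma_\lambda$.
\end{lemma}
\begin{proof}
In the ring $\Z((q))$ of Laurent series we have
$$
\Big(\sum_{i\in M_\lambda}q^{-i}\Big)\Big(\sum_{j\in\Z\setminus M_\mu}q^j\Big)=\Big(\frac q{1-q}+\bar\alpha_\lambda\Big)\Big(\frac1{1-q}-\alpha_\mu\Big)=\frac q{(1-q)^2}+E_{\lambda\mu}.
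$$
So for $k\leq0$, the coefficient $\ell_k$ counts the elements $i\in M_\lambda$ with $i+k\notin M_\mu$. Since $\bar E_{\lambda\mu}=E_{\mu\lambda}$, the coefficients with $k\geq0$ are nonnegative as well, and
$$
\ell_0=|M_\lambda\setminus M_\mu|=|M_\mu\setminus M_\lambda|.
$$
The two sums are $E_{\lambda\mu}(1)$ and $E_{\lambda\mu}'(1)$. They have the stated values because $\bar\alpha_\lambda\alpha_\mu$ has a double zero at $q=1$.
\end{proof}

\begin{example}
For $\lambda=(2)$ and $\mu=(1,1)$ we have $\alpha_\lambda=q-q^{-1}$ and $\alpha_\mu=1-q^{-2}$. This gives
$$
E_{\lambda\lambda}=q^2+q+q^{-1}+q^{-2},\qquad E_{\lambda\mu}=q+2+q^{-3}.
$$
Only the second one has a constant term.
\end{example}

We use plethystic notation. If $A=\sum_\xi c_\xi\xi$ is an integer combination of monomials $\xi$, then $\Omega[A]=\prod_\xi(1-\xi)^{-c_\xi}$. Thus $\Omega[A+B]=\Omega[A]\,\Omega[B]$. The Cauchy identity (\cite[I.4]{Macdonald}) reads
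\begin{equation}\label{eq:Cauchy}
\Omega[zAB]=\sum_\nu z^{|\nu|}\,{\sf s}_\nu[A]\,{\sf s}_\nu[B].
\end{equation}
Here $\nu$ runs over all partitions, and ${\sf s}_\nu[A]$ is the image of the Schur function under the ring homomorphism that sends the complete symmetric functions to the coefficients of $\Omega[zA]$. It has integer coefficients.

Define
$$
N_{\lambda\mu}(z)=\Omega[-zE_{\lambda\mu}]=\prod_k(1-zq^k)^{\ell_k}.
$$
By Lemma~\ref{lem:E}, this is a polynomial of degree $2r$ in $z$, and
\begin{equation}\label{eq:flip}
N_{\lambda\mu}(z)=z^{2r}q^{\gamma_\mu-\gamma_\lambda}N_{\mu\lambda}(z^{-1}).
\end{equation}
Let $X=x_1+\cdots+x_s$ and $Y=y_1+\cdots+y_s$. For a power series $F$ in the $x_i$ and $y_i$, let $\{F\}$ be its part of degree $s$ in the $x_i$ and degree $s$ in the $y_i$. Define
$$
V_{\lambda\mu}(z)=\Big\{\Omega\big[XY+(\alpha_\lambda-z\alpha_\mu)X+(z^{-1}\bar\alpha_\mu-\bar\alpha_\lambda)Y\big]\Big\}.
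$$
The exponents of $z$ in $V_{\lambda\mu}$ lie between $-s$ and $s$. So
$$
P_{\lambda\mu}(z)=z^sN_{\lambda\mu}(z)V_{\lambda\mu}(z)
$$
is a polynomial in $z$ of degree at most $2r+2s$. It is symmetric in the $x_i$ and in the $y_i$.

Now specialize $q$ to a nonzero element of $\K$ that is not a root of unity. The identities that we use hold over $\Z[q,q^{-1}]$, so they remain valid. Let $W$ be the $\K$-vector space with a basis indexed by the partitions of $r$. Let $\Lambda$ be the space of symmetric polynomials that are homogeneous of degree $s$ in $s$ variables; the $p(s)$ Schur polynomials form a basis. We view the family $(P_{\lambda\mu})$ as a polynomial
$$
P(z)=\sum_{k=0}^{2r+2s}P_kz^k,\qquad P_k\in W\otimes\Lambda\otimes W\otimes\Lambda,
$$
where the factors $1,2,3,4$ correspond to $\lambda,x,\mu,y$.

\begin{lemma}\label{lem:split}
Let $r,s\geq1$ and $t,t'\geq0$ be integers with $t+t'\geq2r+2s$. Then we can write $C(p(r),p(s))=S+S'$ over $\K$, with
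$$
\rank_{12}S\leq(t+1)^2p(t),\qquad\rank_{14}S'\leq(t'+1)^2p(t').
$$
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:E} and the choice of $q$, we have $N_{\lambda\mu}(1)\neq0$ if and only if $\lambda=\mu$. Also,
$$
V_{\lambda\lambda}(1)=\{\Omega[XY]\}=\sum_{|\nu|=s}{\sf s}_\nu[X]\,{\sf s}_\nu[Y].
$$
So after rescaling the basis of the first factor, $P(1)$ is equal to $C(p(r),p(s))$. We take
$$
S=\sum_{k\leq t}P_k,\qquad S'=\sum_{k>t}P_k.
$$

First we expand $P$ at $z=0$. Multiplying $V_{\lambda\mu}$ by $z^s$ has the same effect as replacing $Y$ by $zY$. Therefore
\begin{align*}
P_{\lambda\mu}(z)&=\Big\{\Omega\big[zXY+(\alpha_\lambda-z\alpha_\mu)X+(\bar\alpha_\mu-z\bar\alpha_\lambda)Y-zE_{\lambda\mu}\big]\Big\}\\
&=\Big\{\Omega[\alpha_\lambda X-z\bar\beta_\lambda]\ \Omega[\bar\alpha_\mu Y-z\beta_\mu]\ \Omega\big[z(X-\bar\alpha_\lambda)(Y-\alpha_\mu)\big]\Big\}.
\end{align*}
Applying (\ref{eq:Cauchy}) to the last factor gives
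$$
P(z)=\sum_\nu z^{|\nu|}A_\nu(z)\otimes B_\nu(z).
$$
Here $A_\nu(z)$ is the power series with coefficients in the factors $1,2$ whose $\lambda$-component is the part of $x$-degree $s$ in $\Omega[\alpha_\lambda X-z\bar\beta_\lambda]\,{\sf s}_\nu[X-\bar\alpha_\lambda]$. Similarly, $B_\nu(z)$ is a power series with coefficients in the factors $3,4$. The only coefficients of the series $A_\nu$ that contribute to $S$ are those of $z^i$ with $i\leq t$ and $|\nu|\leq t$. There are at most $(t+1)^2p(t)$ of them, and this bounds $\rank_{12}S$.

Next we expand in $w=z^{-1}$. Multiplying $V_{\lambda\mu}$ by $w^s$ has the same effect as replacing $X$ by $wX$. Using (\ref{eq:flip}), we get
\begin{align*}
w^{2r+2s}P_{\lambda\mu}(w^{-1})&=q^{\gamma_\mu-\gamma_\lambda}\Big\{\Omega\big[wXY+(w\alpha_\lambda-\alpha_\mu)X+(w\bar\alpha_\mu-\bar\alpha_\lambda)Y-wE_{\mu\lambda}\big]\Big\}\\
&=q^{\gamma_\mu-\gamma_\lambda}\Big\{\Omega[-\bar\alpha_\lambda Y-w\beta_\lambda]\ \Omega[-\alpha_\mu X-w\bar\beta_\mu]\ \Omega\big[w(Y+\alpha_\lambda)(X+\bar\alpha_\mu)\big]\Big\}.
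\end{align*}
This time (\ref{eq:Cauchy}) separates $\lambda,y$ from $\mu,x$, so
$$
w^{2r+2s}P(w^{-1})=\sum_\nu w^{|\nu|}A'_\nu(w)\otimes B'_\nu(w),
$$
with power series $A'_\nu$ in the factors $1,4$ and $B'_\nu$ in the factors $2,3$. The tensor $S'$ is the sum of the coefficients of $w^j$ with $j<2r+2s-t$. All these $j$ are at most $t'$, so the same count gives the bound on $\rank_{14}S'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CRM}]
Let $r$ and $s$ be the least positive integers with $p(r)\geq m^{a_1}$ and $p(s)\geq m^{a_2}$. Let $t$ and $t'$ be the largest integers with $(t+1)^2p(t)\leq m^{c_1}$ and $(t'+1)^2p(t')\leq m^{c_2}$. By the theorem of Hardy and Ramanujan (\cite{HR}), $\log p(r)\sim\kappa\sqrt r$ for a constant $\kappa>0$. As $m\to\infty$, it follows that
$$
\Big(\frac\kappa{\log m}\Big)^2(r,s,t,t')\longrightarrow(a_1^2,a_2^2,c_1^2,c_2^2).
$$
So $t+t'\geq2r+2s$ for large $m$, and Lemma~\ref{lem:split} applies. The tensor $C(\lfloor m^{a_1}\rfloor,\lfloor m^{a_2}\rfloor)$ is a restriction of $C(p(r),p(s))$, and restricting $S$ and $S'$ does not increase $\rank_{12}S$ or $\rank_{14}S'$.
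\end{proof}

This also completes the proofs of Theorems~\ref{thm:AR} and~\ref{thm:ETR}.

\end{document}
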